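\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\B}{\mathfrak B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Deterministic homogenization at the Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
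\maketitle

\begin{abstract}
We study the slow equation $\dot x=a(x,y)+\eps^{-1}b(x,y)$, where $y$ follows a chaotic flow at speed $\eps^{-2}$ and $b$ has mean zero. Existing proofs of convergence to a diffusion for general $b$ use more than two derivatives in $x$. We show that the exact threshold is Lipschitz continuity. For Lipschitz $b$ the solutions are tight, and they converge when the diffusion matrix is nondegenerate. For $C^1$ coefficients every limit solves the expected stochastic differential equation. Tightness can fail under any weaker modulus of continuity.

The fast flow need not mix. It may be Axiom~A, or be modelled by a Young tower whose return time is merely square integrable. For $C^1$ coefficients we also treat borderline flows of infinite variance, including the infinite horizon Lorentz gas.
\end{abstract}

\section{Introduction}

Fix a flow $\phi_t$ with a compact chaotic invariant set $\Omega$, and an ergodic invariant probability measure $\mu$ on $\Omega$. An orbit $y(t)=\phi_ty_0$ with a random starting point can serve as noise for a slow variable $x\in\R^d$. We consider the ordinary differential equation (ODE)
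\begin{equation}\label{e:ode}
\dot x_\eps=a\big(x_\eps,y(\eps^{-2}t)\big)+\eps^{-1}b\big(x_\eps,y(\eps^{-2}t)\big),\qquad x_\eps(0)=\xi,
\end{equation}
where $\int b(x,y)\,d\mu(y)=0$ for every $x$. The point $\xi$ is fixed, and $y_0$ has a law $\lambda\ll\mu$. Weak convergence, written $\to_w$, and tightness refer to $C([0,T],\R^d)$ and the limit $\eps\to0$.

Kelly and Melbourne \cite{KM17} proved, for a large class of flows, that $x_\eps\to_wX$, where $X$ solves the stochastic differential equation (SDE)
\begin{equation}\label{e:sde}
dX=\tilde a(X)\,dt+\sigma(X)\,dB,\qquad X(0)=\xi .
\end{equation}
Here $\sigma=\Sigma^{1/2}$ and, with $\bar a(x)=\int a(x,y)\,d\mu(y)$,
\begin{equation}\label{e:coeff}
\begin{aligned}
\tilde a^i(x)&=\bar a^i(x)+\sum_k\B\big(b^k(x,\cdot),\partial_kb^i(x,\cdot)\big),\\
\Sigma^{ij}(x)&=\B\big(b^i(x,\cdot),b^j(x,\cdot)\big)+\B\big(b^j(x,\cdot),b^i(x,\cdot)\big),
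\end{aligned}
\end{equation}
for a bilinear form $\B$ determined by the flow.

These formulas contain one derivative of $b$, and a Lipschitz condition is enough to make \eqref{e:ode} well posed. The known convergence theorems require more than two derivatives. For slowly mixing flows they require a number of derivatives that grows with $d$. In this article we close that gap, and we extend the range of flows up to and across the boundary of finite variance.

\subsection{Anosov and Axiom A flows}

Let $\Omega$ be a hyperbolic basic set of a $C^2$ flow, not a single orbit, and let $\mu$ be the equilibrium measure of a H\"older potential. Fix $\kappa\in(0,1)$. By \cite[Theorem 1.1]{KM17}, the limit
\[
\B(v,w)=\lim_{t\to\infty}\frac1t\int_\Omega\int_0^t\int_0^sv\circ\phi_{s'}\,w\circ\phi_s\,ds'\,ds\,d\mu
\]
exists for $v,w$ in the space $C^\kappa_0(\Omega)$ of $\kappa$-H\"older functions of mean zero.

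We regard a coefficient $b$ as a map $x\mapsto b(x,\cdot)\in C^\kappa(\Omega,\R^d)$, and write $b\in\Lip^\kappa$ if this map is bounded and Lipschitz. As in \cite{KM17}, $b\in C^{\alpha,\kappa}$ means that the $x$-derivatives of order at most $\lfloor\alpha\rfloor$ are continuous and bounded in $C^\kappa(\Omega)$, and that those of top order are $(\alpha-\lfloor\alpha\rfloor)$-H\"older as maps into $C^\kappa(\Omega)$. For $\kappa=0$ the space $C(\Omega)$ is used. A subscript $0$ indicates mean zero in $y$. Our condition on the drift is
\begin{itemize}
\item[(A)] $a$ is bounded, Lipschitz in $x$ uniformly in $y$, and $\kappa$-H\"older in $y$ uniformly in $x$.
\end{itemize}
For $b\in\Lip^\kappa_0$, the drift $\tilde a$ is bounded and is defined Lebesgue almost everywhere by \eqref{e:coeff}.

\begin{thm}\label{t:axiomA}
Let $(\Omega,\mu)$ be as above. Suppose that $a$ satisfies (A) and $b\in\Lip^\kappa_0$.
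\begin{itemize}
\item[(i)] The family $x_\eps$ is tight.
\item[(ii)] If $\Sigma(x)$ is positive definite for every $x$, then \eqref{e:sde} has a unique weak solution $X$, and $x_\eps\to_wX$.
\item[(iii)] If $b\in C^{1,\kappa}_0$, then every limit point of $x_\eps$ is a weak solution of \eqref{e:sde}. Hence $x_\eps\to_wX$ whenever \eqref{e:sde} has uniqueness in law. This is the case if $\tilde a$ is Lipschitz, for instance if $D_xb\in\Lip^\kappa$.
\item[(iv)] If $b\in C_0^{2+,\kappa}$, then $x_\eps\to_wX$ also for every $a\in C^{1+,0}$, whether or not (A) holds.
\end{itemize}
\end{thm}

\begin{rmk}
For Axiom~A flows and $\lambda=\mu$, part (iv) is the convergence theorem of \cite{KM17}. We include it because it persists, with no loss of regularity, for all the flows considered below.
\end{rmk}

Neither the Lipschitz condition nor the alternative between (ii) and (iii) can be dropped.

\begin{thm}\label{t:sharp}
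Let $d=2$, $T=1$, $a=0$, $\xi=0$ and $\lambda=\mu$. There is a pair $(\Omega,\mu)$ as above with the following properties.
\begin{itemize}
\item[(a)] Let $\varpi$ be a modulus of continuity with $\varpi(t)/t\to\infty$ as $t\to0$. There is a bounded map $b:\R^2\to C_0^\kappa(\Omega,\R^2)$ with modulus of continuity $O(\varpi)$ such that \eqref{e:ode} is uniquely solvable, $\Sigma\equiv I$, and $x_\eps$ is not tight.
\item[(b)] There is $b\in\Lip_0^\kappa$ with $\Sigma\equiv0$ such that $x_\eps$ converges to a process that solves \eqref{e:sde} for no choice of the function $\tilde a$.
\end{itemize}
\end{thm}

\subsection{Non-uniformly hyperbolic flows}

Theorem~\ref{t:axiomA} is a case of Theorem~\ref{t:abstract}. All four parts hold for the Lorenz attractor, and for suspensions over Young towers with return time in $L^2$.

Parts (i), (iii) and (iv) also hold for flows that just fail to have finite variance. The time scale must then be shortened by a slowly varying factor $\ell$, and the equation becomes
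\begin{equation}\label{e:odeN}
\dot x_\eps=a\big(x_\eps,y(Nt)\big)+\eps N\,b\big(x_\eps,y(Nt)\big),\qquad x_\eps(0)=\xi,\qquad N=\frac1{\eps^2\ell(1/\eps)} .
\end{equation}
For $\ell\equiv1$ this is \eqref{e:ode}.

Our main example is the planar periodic Lorentz gas. Let $Q$ be the torus $\mathbb T^2$ with finitely many disjoint convex $C^3$ scatterers of positive curvature removed. Let $\phi_t$ be the billiard flow on $\Omega=Q\times S^1$, with normalized Liouville measure $\mu$. A \emph{corridor} $\cC$ is a maximal open strip in the plane that misses the lifted scatterers, taken modulo $\Z^2$, together with one of its two unit directions $e_\cC$. It projects to a cylinder in $Q$ of circumference $L_\cC$. There are finitely many corridors, and the horizon is infinite if there is at least one.

\begin{thm}\label{t:lorentz}
Suppose that the horizon is infinite, that $a$ satisfies (A) and that $b\in C_0^{1,\kappa}$. Take $\ell=\log$ in \eqref{e:odeN}. Then $x_\eps$ is tight, and every limit point is a weak solution of the Stratonovich equation
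\[
dX=\bar a(X)\,dt+\sum_\cC b_\cC(X)\circ dB_\cC,\qquad b_\cC(x)=\frac1{\sqrt{\pi|Q|L_\cC}}\int_\cC b(x,q,e_\cC)\,dq,
\]
with $X(0)=\xi$ and independent Brownian motions $B_\cC$. If each $Db_\cC$ is Lipschitz, or if the vectors $b_\cC(x)$ span $\R^d$ for every $x$, then $x_\eps\to_wX$.
\end{thm}

\subsection{Previous results}

Diffusion limits for equations driven by mixing noise go back to \cite{Kh66,PK74}. Dolgopyat \cite{D04,D05} treated partially hyperbolic fast maps. Without mixing assumptions, additive and exact multiplicative noise were handled in \cite{MS11,GM13}, and products $b=h(x)v(y)$ in \cite{KM16}. For general $b$, the abstract theorem of \cite{KM17} assumes an iterated invariance principle and iterated moment bounds of order $q>3$. It requires $b\in C^{\alpha,\kappa}$ with $\alpha>2+2/(q-1)+d/q$.

The strongest result known to us is due to Chevyrev, Friz, Korepanov, Melbourne and Zhang \cite{CFKMZ}. It needs $q>1$, $a\in C^{1+,0}$ and $\alpha>2+d/q$. Its hypotheses were verified for expanding Young towers with return time in $L^{q+1}$ in \cite{KKM22}, and for hyperbolic towers with the corresponding tails in \cite{FV22,FV23}. Return times that are only in $L^2$ are therefore excluded, and near that endpoint about $d+2$ derivatives are needed.

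In the borderline regime, limit theorems for Birkhoff sums and for the displacement of the Lorentz gas are known \cite{G04,SzV07,CD09}. We know of no earlier homogenization theorem there for general $b$.

Our abstract hypothesis is a symbolic model rather than an iterated invariance principle. It covers the Axiom~A, Lorenz and Young tower examples of \cite{KM17}, but it is not implied by the abstract hypotheses of \cite{KM17,CFKMZ}. We do not discuss discrete time or families of fast systems.

\subsection{Outline of the article}

Rough path proofs estimate the noise simultaneously at all $x$, and then use continuity of the solution map. The first step costs $d/q$ derivatives and the second costs more than two. We instead estimate conditional expectations along the solution and use the martingale problem, in the tradition of \cite{Kh66,PK74,D04,DL15}.

Section~\ref{s:abstract} states the abstract result. Section~\ref{s:induced} shows that the slow variable depends only weakly on the future of the symbolic process. Tightness follows in Section~\ref{s:tight}, and the limit is identified in Section~\ref{s:limit}.

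A Lipschitz $b$ may be far from linear, at the scale $\eps$ of a single step, on a set of small measure. We must show that the solution rarely visits this set. For this we adapt Krylov's method of convex functions \cite{Kr80} to a conditioned shift of the solution in the sense of Kurtz \cite{Ku75}. Krylov's estimates were applied to diffusion approximation of semimartingales in \cite{KL02}.

Section~\ref{s:drift} proves part (iv), Section~\ref{s:border} treats the borderline flows, and Section~\ref{s:sharp} proves Theorem~\ref{t:sharp}.

\subsection{Notation}

The norm of $C^\kappa(\Omega)$ is $\|\cdot\|_\kappa$. We write $C^{2+}$ for the union of the spaces $C^\alpha$ with $\alpha>2$, and similarly $C^{1+}$. Lebesgue measure is $|\cdot|$. Constants $C$ may change from line to line and never depend on $\eps$. Estimates are asserted for sufficiently small $\eps$.

\section{The abstract convergence result}\label{s:abstract}

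Let $\phi_t$ be a measurable flow or semiflow on a compact metric space $(\Omega,d_\Omega)$. Let $\mathcal A$ be a countable alphabet and $F$ the shift on $\mathcal A^\Z$. Let $Y\subset\mathcal A^\Z$ be an invariant Borel set with an invariant probability measure $\nu$.

To each $\omega\in Y$ we attach an orbit segment, or \emph{excursion}. It is specified by a starting point $\gamma_0(\omega)\in\Omega$ and a speed $\rho(\omega,u)\ge0$, $u\in[0,1]$, both measurable. Put
\[
\gamma(\omega,u)=\phi_{\int_0^u\rho(\omega,u')du'}\gamma_0(\omega),\qquad r(\omega)=\int_0^1\rho(\omega,u)\,du,\qquad \bar r=\int r\,d\nu .
\]
We require that $0<\bar r<\infty$, that $\gamma(\omega,1)=\gamma_0(F\omega)$, and that $\mu$ is the image of $\bar r^{-1}\rho\,d\nu\,du$ under $\gamma$. For $v,w\in C^\kappa(\Omega)$ define
\[
\tilde v=\int_0^rv(\phi_s\gamma_0)\,ds,\qquad S(v,w)=\int_0^r\int_0^sv(\phi_{s'}\gamma_0)\,w(\phi_s\gamma_0)\,ds'\,ds .
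\]
Thus $\int\tilde v\,d\nu=\bar r\int v\,d\mu$. Fix $\theta\in(0,1)$.

\begin{ass}\label{a:mix}
For $n\ge0$, $A\in\sigma(\omega_k:k<0)$ and $A'\in\sigma(\omega_k:k\ge n)$,
\[
|\nu(A\cap A')-\nu(A)\nu(A')|\le C\theta^n\nu(A)\nu(A').
\]
\end{ass}

\begin{ass}\label{a:reg}
There is a function $\tau=\tau(\omega_0)\ge1$ with $r\le\tau$ such that, whenever $n\ge0$ and $\omega_k=\omega'_k$ for $|k|\le n$,
\[
\int_0^1\Big(|\rho(\omega,u)-\rho(\omega',u)|+\rho(\omega,u)\,d_\Omega\big(\gamma(\omega,u),\gamma(\omega',u)\big)^\kappa\Big)du\le\tau(\omega_0)\theta^n .
\]
\end{ass}

\begin{ass}\label{a:mom}
One of the following holds.
\begin{itemize}
\item[(I)] $\tau\in L^2(\nu)$. We then put $\ell\equiv1$ and, for $v,w\in C_0^\kappa(\Omega)$,
\begin{equation}\label{e:B}
\B(v,w)=\frac1{\bar r}\Big(\int S(v,w)\,d\nu+\sum_{j\ge1}\int\tilde v\;\tilde w\circ F^j\,d\nu\Big).
\end{equation}
\item[(II)] There is a slowly varying function $\ell(t)\to\infty$ with
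$\int_{\tau\le t}\tau^2d\nu=O(\ell(t))$ and $t\int_{\tau>t}\tau\,d\nu=o(\ell(t))$, and for all $v,w\in C_0^\kappa(\Omega)$ the following limit exists:
\[
\B(v,w)=\lim_{t\to\infty}\frac1{\bar r\,\ell(t)}\int_{\tau\le t}S(v,w)\,d\nu .
\]
\end{itemize}
\end{ass}

Assumption~\ref{a:mix} concerns the symbols only. It allows, for example, a constant roof function $r$.

\begin{thm}\label{t:abstract}
Suppose that Assumptions \ref{a:mix}--\ref{a:mom} hold, that $a$ satisfies (A) and that $b\in\Lip_0^\kappa$. Let $x_\eps$ solve \eqref{e:odeN}, where $y_0$ has a law $\lambda\ll\mu$. Then conclusions (i), (iii) and (iv) of Theorem~\ref{t:axiomA} hold. In case (I), so does conclusion (ii).
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:axiomA}]
By \cite{BR75,Bo75}, the flow is modelled by a suspension over a mixing subshift of finite type with a Gibbs measure $\nu$, and such measures satisfy Assumption~\ref{a:mix}. The roof function and the coding map are H\"older, so
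\begin{equation}\label{e:susp}
|r(\omega)-r(\omega')|+d_\Omega(\gamma_0(\omega),\gamma_0(\omega'))\le C\theta^n\quad\text{if $\omega_k=\omega'_k$ for $|k|\le n$.}
\end{equation}
Take $\rho(\omega,u)=r(\omega)$. Since $r$ is bounded and the flow is smooth, Assumption~\ref{a:reg} holds with $\tau$ constant, after increasing $\theta$. So we are in case (I). The two definitions of $\B$ agree by \cite[Remark 2.5]{KM17}.
\end{proof}

\begin{rmk}[Lorenz attractor]
By \cite{AMV15,AM16}, the Lorenz flow is modelled by a suspension over a skew product with a full-branch uniformly expanding base and uniformly contracting fibres. The roof function has bounded derivative along inverse branches and exponential tails. Assumption~\ref{a:mix} holds by \cite{AD01}, and \eqref{e:susp} holds as well.

With $\rho=r$, Gronwall's inequality gives $d_\Omega(\gamma(\omega,u),\gamma(\omega',u))\le Ce^{Lr}\theta^n$ for some $L$. So we may take $\tau$ to be the supremum of $C(1+r)e^{\kappa Lr}$ over the cylinder of $\omega_0$. This is in $L^2$ when $\kappa$ is small, and decreasing $\kappa$ costs nothing.
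\end{rmk}

\begin{rmk}[Young towers]\label{r:young}
Let $\phi_t$ be a suspension, with bounded H\"older roof function $h$, over a map $\Pi$ modelled by a Young tower with return time $R$ \cite{Y98,Y99,MV16}. Let $(Y,F,\nu)$ be the natural extension of $\Pi^R$, coded by the tower partition. Then $R=R(\omega_0)$, and Assumption~\ref{a:mix} holds by \cite{AD01}. The contraction and backward contraction axioms give
\begin{equation}\label{e:young}
\dist\big(\Pi^j\gamma_0(\omega),\Pi^j\gamma_0(\omega')\big)\le C\theta^n,\quad0\le j\le R,\quad\text{if $\omega_k=\omega'_k$ for $|k|\le n$.}
\end{equation}
Put $\rho(\omega,u)=R\,h(\Pi^j\gamma_0(\omega))$ for $j\le Ru<j+1$. Then Assumption~\ref{a:reg} holds with $\tau=CR$, after increasing $\theta$. Thus case (I) is exactly the condition $R\in L^2$.
\end{rmk}

\begin{rmk}
The two moment conditions in (II) hold with $\ell=\log$ if $\nu(\tau>t)=O(t^{-2})$. They also hold with $\ell(t)=\int_{\tau\le t}\tau^2d\nu$ whenever this function is unbounded and slowly varying. Slow variation of the truncated second moment is the classical necessary and sufficient condition for a Gaussian limit of independent variables $\pm\tau$.
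\end{rmk}

We end this section with some consequences of the assumptions. We work on $Y\times[0,1]$, with coordinates $(\omega,U)$ and measure $\PP=\nu\times\mathrm{Leb}$. Put
\[
\cF_m=\sigma(U,\ \omega_k:k<m),\qquad \E_m=\E(\,\cdot\mid\cF_m),\qquad\beta=\theta^{1/4}.
\]
By Assumption~\ref{a:mix}, the conditional law of $(\omega_k)_{k\ge m+n}$ given $\cF_m$ has density $1+O(\theta^n)$ with respect to its unconditional law. In particular, $\E_mG\le C\,\E G$ for nonnegative functions $G$ of $(\omega_k)_{k\ge m}$. We use this without comment.

Let $K\ge0$, and let $\Gamma\ge0$ be an integrable function of $\omega_{-K},\dots,\omega_0$. Call $G:Y\to\R$ \emph{$\Gamma$-regular} if $|G|\le\Gamma$ and
\[
|G(\omega)-G(\omega')|\le\Gamma(\omega)\theta^j\quad\text{whenever $j\ge0$ and $\omega,\omega'$ agree on $[-K-j,j]$.}
\]
By Assumption~\ref{a:reg}, with $K=0$, the function $\tilde v$ is $\|v\|_\kappa\tau$-regular and $S(v,w)$ is $2\|v\|_\kappa\|w\|_\kappa\tau^2$-regular. Also $|\tilde v|\le\|v\|_\infty\tau$ and $|S(v,w)|\le\|v\|_\infty\|w\|_\infty\tau^2$.

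\begin{lemma}\label{l:mix}
If $G$ is $\Gamma$-regular and $n\ge m+K$, then
\[
\Big|\E_m(G\circ F^n)-\int G\,d\nu\Big|\le C\theta^{(n-m-K)/2}\int\Gamma\,d\nu .
\]
This remains true if $G$ and $\Gamma$ depend on an $\cF_m$-measurable parameter, which is held fixed in the integrals.
\end{lemma}

\begin{proof}
Let $j=\lfloor(n-m-K)/2\rfloor$, and let $G_j$ be the conditional expectation of $G$ given $\omega_{-K-j},\dots,\omega_j$. Then $|G-G_j|\le\Gamma\theta^j$ and $|G_j|\le\Gamma$. The function $G_j\circ F^n$ depends only on coordinates $k\ge m+j$. Now apply the density estimate above.
\end{proof}

\begin{prop}\label{p:B}
Let $v,w\in C_0^\kappa(\Omega)$.
\begin{itemize}
\item[(a)] $|\int\tilde v\,\tilde w\circ F^j\,d\nu|\le C\beta^j\|v\|_\kappa\|w\|_\kappa$ for $j\ge1$.
\item[(b)] The form $\B$ is bounded and positive semidefinite. On bounded subsets of $C_0^\kappa(\Omega)$ it is continuous for the supremum norm. In case (I),
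\begin{equation}\label{e:var}
\int\Big(\sum_{0\le j<J}\tilde v\circ F^j\Big)^2d\nu=2J\bar r\,\B(v,v)+O(\|v\|_\kappa^2).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $l=\lceil j/2\rceil$. Then $|\tilde v-\E_l\tilde v|\le\|v\|_\kappa\tau(\omega_0)\theta^{l-1}$ and $\E[\tau(\omega_0)\tau(\omega_j)]\le C$. Lemma~\ref{l:mix} gives $|\E_l(\tilde w\circ F^j)|\le C\theta^{(j-l)/2}\|w\|_\kappa$. Together these prove (a).

(b) In case (I), each term of \eqref{e:B} is bounded by $C\|v\|_\infty\|w\|_\infty$, and (a) controls the tail. In case (II), $|\B(v,w)|\le C\|v\|_\infty\|w\|_\infty$. Finally $S(v,v)=\frac12\tilde v^2$. This gives positivity in case (II). In case (I) it gives \eqref{e:var}, by (a), and hence positivity.
\end{proof}

\begin{prop}\label{p:coeff}
Let $a$ satisfy (A) and let $b\in\Lip_0^\kappa$.
\begin{itemize}
\item[(a)] At almost every $x$, the map $b:\R^d\to C(\Omega,\R^d)$ is differentiable. At such points the derivatives $\partial_kb^i(x,\cdot)$ lie in a fixed bounded subset of $C_0^\kappa(\Omega)$.
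\item[(b)] The matrix $\sigma$ is bounded and Lipschitz.
\item[(c)] Put $\tilde a=\bar a$ where $b$ is not differentiable. Then \eqref{e:sde} has a unique weak solution if $\tilde a$ is Lipschitz, or if $\Sigma$ is everywhere positive definite.
\end{itemize}
\end{prop}

\begin{proof}
(a) Apply Rademacher's theorem to $b(\cdot,y)$ for $y$ in a countable dense set. The difference quotients are bounded in $C_0^\kappa$, hence equicontinuous, so their convergence is uniform in $y$.

(b) Consider the Hilbert space defined by the form $\B(v,w)+\B(w,v)$. Then $\Sigma(x)=A_x^*A_x$, where $A_xe=e\cdot b(x,\cdot)$, and $x\mapsto A_x$ is bounded and Lipschitz. Now use the Hilbert--Schmidt inequality $\|(A^*A)^{1/2}-(A'^*A')^{1/2}\|\le\sqrt2\|A-A'\|$ of \cite{AY81}.

(c) The first case is standard. In the second, $\tilde a$ is bounded and measurable, and $\Sigma$ is bounded, continuous and positive definite. The martingale problem is then well posed by \cite[Theorem 7.2.1]{SV}.
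\end{proof}

\section{Some estimates for the induced system}\label{s:induced}

\subsection{Truncation}

For each fixed $\eta>0$, Assumption~\ref{a:mom} gives $\eps N\int_{\tau>\eta/\eps}\tau\,d\nu\to0$. So we can choose $\eta=\eta_\eps\to0$, with $\eta\ge\sqrt\eps$, such that
\begin{equation}\label{e:trunc}
\eps N\int_{\tau>\eta/\eps}\tau\,d\nu=o(\eta),\qquad\text{and hence}\qquad N\nu(\tau>\eta/\eps)\to0 .
\end{equation}
Let $\chi=1_{\{\tau\le\eta/\eps\}}$, $\chi_j=\chi\circ F^j$ and $\tau_j=\chi_j\tau(\omega_j)$. Then
\begin{equation}\label{e:basic}
\eps\tau_j\le\eta,\qquad \E\tau_j\le C,\qquad\eps^2\E\tau_j^2\le C/N,\qquad \eps^2\le1/N=o(\eps).
\end{equation}

\begin{lemma}\label{l:Btrunc}
For fixed $K\ge1$, uniformly for $v,w$ in a bounded subset of $C_0^\kappa(\Omega)$,
\[
\eps^2\int\chi S(v,w)\,d\nu+\eps^2\sum_{j=1}^K\int(\chi\tilde v)\circ F^{-j}\,\chi\tilde w\,d\nu=\frac{\bar r}N\big(\B(v,w)+O(\beta^K)+o(1)\big).
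\]
\end{lemma}

\begin{proof}
In case (I), use dominated convergence and Proposition~\ref{p:B}(a).

In case (II), the sum over $j$ is $O(K\eps^2)=o(1/N)$. By \eqref{e:trunc},
\[
\eps^2\int_{\eta/\eps<\tau\le1/\eps}\tau^2d\nu\le\eps\int_{\tau>\eta/\eps}\tau\,d\nu=o(1/N),
\]
so $\chi$ may be replaced by $1_{\{\tau\le1/\eps\}}$. The convergence in (II) is uniform on bounded sets by the Arzel\`a--Ascoli theorem, since the forms involved are uniformly bounded for the supremum norm.
\end{proof}

Take $y_0=\gamma(\omega,U)$. Its law is $\lambda$ under the measure $Z\,d\PP$, where
\begin{equation}\label{e:Z}
Z=\bar r^{-1}\rho\,(d\lambda/d\mu)\circ\gamma\in L^1(\PP).
\end{equation}
We measure time in excursions. For $s=n+u$ with $u\in[0,1)$, put
\[
\gamma(s)=\gamma(F^n\omega,u),\qquad\rho_\eps(s)=1_{\{s\ge U\}}\,\chi_n\,\rho(F^n\omega,u),
\]
and let $x(s)$ solve
\begin{equation}\label{e:ind}
\frac{dx}{ds}=\rho_\eps(s)\,c\big(x,\gamma(s)\big),\qquad x(0)=\xi,\qquad c=\eps b+N^{-1}a .
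\end{equation}
This is \eqref{e:odeN} after a time change, with the long excursions deleted. Write
\[
x_n=x(n),\qquad\bar x_n=\E_nx_n,\qquad\Theta_n=\sum_{0\le j<n}\theta^{(n-j)/2}\tau_j .
\]
Note that $\Theta_n$ is $\cF_n$-measurable, $\E\Theta_n\le C$ and $\eps\Theta_n\le C\eta$. Also $|x(s)-x_n|\le C\eps\tau_n$ on $[n,n+1]$.

Since $1/N=o(\eps)$, the constants in Sections \ref{s:induced} and \ref{s:tight} depend on $a$ only through $\sup|a|$, once $\eps$ is below a threshold depending on $a$. Neither the constants nor the threshold depend on $\xi$.

\subsection{Dependence on the future}

\begin{lemma}\label{l:future}
For $0\le n\le l$ we have $|x_n-\E_lx_n|\le C\eps\theta^{l-n}\Theta_n$. In particular $|x_n-\bar x_n|\le C\eta$.
\end{lemma}

\begin{proof}
Let $x,x'$ correspond to the same $U$ and to sequences $\omega,\omega'$ that agree for $k<l$. For $j<n$, the sequences $F^j\omega$ and $F^j\omega'$ agree for $|k|\le l-1-j$. The field $c$ is Lipschitz in $x$ and H\"older in $y$, with constants $C\eps$. Assumption~\ref{a:reg} and Gronwall's inequality give
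\[
|x_{j+1}-x'_{j+1}|\le e^{C\eps\tau_j}\big(|x_j-x'_j|+C\eps\tau_j\theta^{l-1-j}\big).
\]
For small $\eps$ we have $e^{C\eps\tau_j}\le e^{C\eta}\le\theta^{-1/2}$. Iterating, $|x_n-x'_n|\le C\eps\theta^{l-n}\Theta_n$. Now average over $\omega'$.
\end{proof}

The next lemma gains a factor $\eps$ from one Lipschitz bound. For $g\in\Lip_0^\kappa$, let $\tilde g(x,\cdot)$ be the function on $Y$ induced by $g(x,\cdot)$.

\begin{lemma}\label{l:decor}
Let $g$ range over a bounded set of real-valued functions in $\Lip_0^\kappa$. For $K\ge0$ and $0\le m\le n-K$,
\[
\big|\eps\,\E_m[\chi_n\tilde g(x_{n-K},F^n\omega)]\big|\le C\big(\eps^2\beta^K+\eps\beta^{n-m}+\eta/N\big).
\]
\end{lemma}

\begin{proof}
Put $G(x,\cdot)=\chi\tilde g(x,\cdot)-\int\chi\tilde g(x,\cdot)\,d\nu$. Since $\tilde g(x,\cdot)$ has mean zero, the subtracted constant is $O(\eta/(\eps N))$ by \eqref{e:trunc}. The functions $G(x,\cdot)$ and $(G(x,\cdot)-G(x',\cdot))/|x-x'|$ are $C\tau$-regular and have mean zero. Write
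\[
G(x_{n-K},F^n\omega)=G(x_m,F^n\omega)+\sum_{j=m}^{n-K-1}\Delta_j,\qquad\Delta_j=G(x_{j+1},F^n\omega)-G(x_j,F^n\omega).
\]

For the term $\Delta_j$, let $l=\lceil(j+n)/2\rceil$, so that $j+1\le l\le n$. Replace $x_j$ and $x_{j+1}$ by $\E_lx_j$ and $\E_lx_{j+1}$. By Lemma~\ref{l:future}, this changes $\Delta_j$ by at most $C\tau(\omega_n)\eps\theta^{l-j}\Theta_{j+1}$. The new arguments are $\cF_l$-measurable and differ by at most $C\eps\tau_j\le C\eps\Theta_{j+1}$. Hence Lemma~\ref{l:mix} gives
\[
|\E_l\Delta_j|\le C\eps\big(\theta^{l-j}+\theta^{(n-l)/2}\big)\Theta_{j+1}\le C\eps\beta^{n-j}\Theta_{j+1}.
\]
Now $\E_m\Theta_{j+1}\le C+\beta^{2(j-m)}\Theta_m$ and $\eps\Theta_m\le C$. Therefore
\[
\sum_j|\E_m\Delta_j|\le C(\eps\beta^K+\beta^{n-m}).
\]
The same replacement, with $l=\lceil(m+n)/2\rceil$, gives $|\E_mG(x_m,F^n\omega)|\le C\beta^{n-m}$.
\end{proof}

\section{Tightness}\label{s:tight}

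Let $f:\R^d\to\R$ have a bounded Lipschitz gradient, and put $g=b\cdot\nabla f\in\Lip_0^\kappa$. For $K\ge0$ and $n>K$, the chain rule gives
\begin{equation}\label{e:split}
f(x_{n+1})-f(x_n)=I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&=\eps\chi_n\tilde g(x_{n-K},F^n\omega),\\
I_2&=\eps\int_n^{n+1}\rho_\eps(s)\big\{g(x(s),\gamma(s))-g(x_{n-K},\gamma(s))\big\}ds,\\
I_3&=N^{-1}\int_n^{n+1}\rho_\eps(s)\,(a\cdot\nabla f)(x(s),\gamma(s))\,ds .
\end{align*}
Set $\Gamma_n=\eps^2\tau_n\sum_{j=n-K}^n\tau_j+N^{-1}\tau_n$. By \eqref{e:basic},
\begin{equation}\label{e:Gamma}
|I_2|+|I_3|\le C\Gamma_n,\qquad\E_m\Gamma_n\le C(K+1)/N\quad\text{for $m\le n-K$.}
\end{equation}
Taking $K=0$ and applying Lemma~\ref{l:decor}, we obtain the basic estimate
\begin{equation}\label{e:apriori}
\big|\E_m[f(x_{n+1})-f(x_n)]\big|\le C\big(N^{-1}+\eps\beta^{n-m}\big),\qquad1\le m\le n .
\end{equation}
The constant depends on $f$ only through the supremum and the Lipschitz constant of $\nabla f$.

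\begin{lemma}\label{l:incr}
Let $\Phi(x)=\sqrt{1+|x|^2}-1$. For $0\le m\le n$,
\[
\E_m\Phi(\bar x_n-\bar x_m)\le C\big((n-m)/N+\eta\big).
\]
The same holds if $m$ is a stopping time and $n\ge m$ is $\cF_m$-measurable.
\end{lemma}

\begin{proof}
Sum \eqref{e:apriori} for $f=\Phi(\cdot-z)$. The resulting bound holds simultaneously for rational $z$, and hence for all $z$ by continuity. So we may take $z=\bar x_m$. Replacing $x_j$ by $\bar x_j$, and including the initial step when $m=0$, costs $C\eta$. For random $m,n$, decompose according to their values.
\end{proof}

\begin{cor}\label{c:tight}
Under $Z\,d\PP$, the processes $X_\eps(t)=\bar x_{\lfloor Nt/\bar r\rfloor}$ are tight in the Skorokhod space and have continuous limits. Moreover $\sup_{t\le T}|x_\eps(t)-X_\eps(t)|\to0$ in probability. In particular, Theorem~\ref{t:abstract}(i) holds.
\end{cor}

\begin{proof}
Both claims are inherited by absolutely continuous measures, so we work under $\PP$. By Lemma~\ref{l:incr}, the marginals of $X_\eps$ are tight. Also, the increment of $X_\eps$ over an interval of length $o(1)$ following a stopping time tends to zero in probability. Aldous' criterion \cite{Al78} gives tightness on every bounded interval. The jumps are at most $C\eta$, so the limits are continuous.

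By \eqref{e:trunc}, with probability tending to one, no excursion with $n\le n_1=\lceil2TN/\bar r\rceil$ is deleted. On this event, let $t_n=N^{-1}\int_0^n\rho_\eps\,ds$. Then $x_\eps(t_n)=x_n$, and $|x_\eps-\bar x_n|\le C\eta$ on $[t_n,t_{n+1}]$. By the ergodic theorem, $\max_{n\le n_1}|t_n-n\bar r/N|\to0$ in probability. Tightness with continuous limits allows us to remove this time change.
\end{proof}

The following bound is needed only in Section~\ref{s:drift}.

\begin{lemma}\label{l:exp}
For all $p,T>0$, we have $\E\exp\big(p\sup_{s\le TN}|x(s)-\xi|\big)\le C_{p,T}$ for small $\eps$.
\end{lemma}

\begin{proof}
Let $m_0=0$, and let $m_{k+1}$ be the first $n>m_k$ with $|\bar x_n-\bar x_{m_k}|\ge1$. Fix $\delta>0$ and put $n=m_k+\lfloor\delta N\rfloor$. If $m_{k+1}\le n$, then $\bar x_n$ is at distance at least $\frac12$ from $\bar x_{m_k}$ or from $\bar x_{m_{k+1}}$. Applying Lemma~\ref{l:incr} at these two stopping times gives, once $\eta\le\delta$,
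\[
\PP(m_{k+1}-m_k\le\delta N\mid\cF_{m_k})\le C\delta .
\]
If $m_k\le TN$, at least $k-T/\delta$ of the first $k$ gaps are at most $\delta N$. Hence $\PP(m_k\le TN)\le2^k(C\delta)^{k-T/\delta}$. On $\{m_k>TN\}$ the supremum is at most $2k+1$. Now choose $\delta$ with $2C\delta e^{2p}<1$.
\end{proof}

\section{Characterizing the limit as a diffusion}\label{s:limit}

\subsection{The generator}

Let $\cL$ be the generator of \eqref{e:sde}. Fix $f\in C_c^\infty(\R^d)$ and put $g=b\cdot\nabla f$. At points where $b$ is differentiable, and off the support of $f$,
\begin{equation}\label{e:div}
\cL f(x)=\bar a(x)\cdot\nabla f(x)+\sum_k\B\big(b^k(x,\cdot),\partial_kg(x,\cdot)\big).
\end{equation}
Call a closed set $\cG\subset\R^d$ \emph{good} if it consists of such points, $D_xg:\cG\to C(\Omega,\R^d)$ is continuous, and
\begin{equation}\label{e:good}
\sup_{x\in\cG,\,y\in\Omega}|g(x+h,y)-g(x,y)-D_xg(x,y)h|=o(|h|)\quad\text{as }h\to0 .
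\end{equation}

If $b\in C^{1,\kappa}$, then $\R^d$ is good. In general, fix a closed ball whose interior contains the support of $f$. By Proposition~\ref{p:coeff}(a) and the theorems of Lusin and Egorov, there are good sets whose complements lie in this ball and have arbitrarily small measure.

By Proposition~\ref{p:B}(b), $\cL f$ is continuous on any good set $\cG$. We extend $\cL f|_\cG$ to a function $\Lambda\in C_c(\R^d)$ with the same supremum norm.

\begin{prop}\label{p:gen}
Let $\cG$ be good and $K\ge1$. For $1\le m\le n-2K$,
\begin{multline*}
\E\Big|\E_m\Big[f(x_{n+1})-f(x_n)-\frac{\bar r}N\Lambda(x_n)\Big]\Big|\\
\le\frac CN\Big(K\beta^K+K\,\PP\big(\dist(\bar x_{n-2K},\cG)>\eps\big)+o(1)\Big)+C\eps\beta^{n-m}.
\end{multline*}
Here $C$ is independent of $K$ and $\cG$. The term $o(1)$ is uniform in $m,n$ for fixed $K$ and $\cG$.
\end{prop}

\begin{proof}
We use \eqref{e:split}. Lemma~\ref{l:decor} bounds $\E_mI_1$ as required.

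Put $q=n-2K$ and $A=\{\dist(\bar x_q,\cG)\le\eps\}\in\cF_q$. By \eqref{e:Gamma}, the remaining terms contribute at most $CK\,\PP(A^c)/N$ on $A^c$.

From now on we work on $A$. Let $x_*$ be an $\cF_q$-measurable nearest point of $\cG$ to $\bar x_q$, and put
\[
W=1+\Theta_q+\sum_{j=q}^n\tau_j .
\]
By Lemma~\ref{l:future}, $|x(s)-x_*|\le C\eps W$ for $s\in[q,n+1]$. Moreover $\eps W\le CK\eta$, a deterministic bound that tends to zero. Since $b$ is Lipschitz and $1/N=o(\eps)$, for $s\in[n,n+1]$ we have
\[
x(s)-x_{n-K}=\eps\int_{n-K}^s\rho_\eps(s')\,b(x_*,\gamma(s'))\,ds'+o(1)\,\eps W .
\]
Applying \eqref{e:good} twice at $x_*$,
\[
g(x(s),y)-g(x_{n-K},y)=D_xg(x_*,y)\big(x(s)-x_{n-K}\big)+o(1)\,\eps W .
\]
Substituting into $I_2$, and freezing $x$ in $I_3$, we find
\[
I_2+I_3=\Psi\circ F^n+o(1)\big(\eps^2W+N^{-1}\big)\tau_n .
\]
Here, with $v_k=b^k(x_*,\cdot)$, $w_k=\partial_kg(x_*,\cdot)$ and $v_0=(a\cdot\nabla f)(x_*,\cdot)$,
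\[
\Psi=\eps^2\sum_{k=1}^d\Big(\chi S(v_k,w_k)+\sum_{j=1}^K(\chi\tilde v_k)\circ F^{-j}\,\chi\tilde w_k\Big)+N^{-1}\chi\tilde v_0 .
\]
The shifts do not act on the parameter $x_*$. Since $\eps^2\E(W\tau_n)\le CK/N$, the error term has expectation $o(1/N)$.

For fixed $x_*$, the function $\Psi$ is $C\Gamma_0$-regular. Lemma~\ref{l:mix}, Lemma~\ref{l:Btrunc} and \eqref{e:div} therefore give
\[
\E_q(\Psi\circ F^n)=\int\Psi\,d\nu+O(K\theta^{K/2}/N)=\frac{\bar r}N\big(\cL f(x_*)+O(K\beta^K)+o(1)\big).
\]
Finally $\cL f(x_*)=\Lambda(x_*)=\Lambda(x_n)+o(1)$, by uniform continuity of $\Lambda$.
\end{proof}

\subsection{An occupation estimate}

The next result controls the probability in Proposition~\ref{p:gen}. It has to hold at the scale $\eps$ itself, so it cannot be deduced from an estimate for the limit process.

\begin{prop}\label{p:occ}
Suppose that we are in case (I) and that $\Sigma$ is everywhere positive definite. Fix $T>0$ and a ball in $\R^d$. For open subsets $\cO$ of this ball,
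\[
P(\cO):=\limsup_{\eps\to0}\ \eps^2\sum_{1\le n\le T\eps^{-2}}\PP\big(\dist(\bar x_n,\R^d\setminus\cO)>\eps\big)\longrightarrow0\quad\text{as }|\cO|\to0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a process with bounded drift.} Here $N=\eps^{-2}$. Let $L=\lfloor1/\eps\rfloor$ and $z_n=\E_nx_{n+L}$. Apply \eqref{e:apriori} to the coordinate functions. For $n\ge1$ this gives
\begin{equation}\label{e:z}
|z_n-\bar x_n|\le C\eps,\qquad|\E_nz_{n+1}-z_n|=|\E_n(x_{n+L+1}-x_{n+L})|\le C\eps^2 .
\end{equation}

\emph{Step 2: nondegeneracy.} Fix $M\ge1$. Let $A_n\in\cF_n$ be the event that $\Theta_n\le M$ and $\bar x_n$ lies in the given ball. We claim that there are $J\ge1$ and $c_M>0$ such that $\zeta_n=\eps^{-1}(z_{n+J}-z_n)$ satisfies
\begin{equation}\label{e:nondeg}
\E_n\big[e^{-|\zeta_n|}\zeta_n\otimes\zeta_n\big]\ge c_MI\quad\text{on }A_n .
\end{equation}

Let $\|\cdot\|_{(n)}$ denote the $L^2$ norm conditional on $\cF_n$. Fix a unit vector $e$, and put $v=e\cdot b(\bar x_n,\cdot)$ and $V_J=\sum_{0\le j<J}\tilde v\circ F^j$. We treat $\bar x_n$ as a parameter.

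By \eqref{e:z} and Lemma~\ref{l:future}, $|z_j-x_j|\le C\eps(1+\Theta_j)$. Also $\|\Theta_{n+J}\|_{(n)}\le\Theta_n+C$. On $[n,n+J]$ we have $|x(s)-\bar x_n|\le CJ\eta$, and $\tau(1-\chi)\to0$ in $L^2$. Therefore, on $A_n$,
\begin{equation}\label{e:zeta}
\|e\cdot\zeta_n-V_J\circ F^n\|_{(n)}\le CM+o(1),
\end{equation}
where $C$ is independent of $J$.

Choose $i$ so large that the conditional density of $(\omega_k)_{k\ge n+i}$ given $\cF_n$ is at least $\frac14$. Let $V'$ be the conditional expectation of $V_J$ given $(\omega_k)_{k\ge i}$. Regularity of $\tilde v$ gives $|V_J-V'|\le C\sum_{j\ge0}\theta^j\tau(\omega_j)$. For the terms with $j<i$ we use here that the conditional expectation of $\tau(\omega_j)$ is bounded, by Assumption~\ref{a:mix}. Hence, by \eqref{e:var} and positivity of $\Sigma$ on the ball,
\[
\|V_J\circ F^n\|_{(n)}\ge\tfrac12\|V'\|_{L^2(\nu)}-C\ge\tfrac12\|V_J\|_{L^2(\nu)}-C\ge c_0\sqrt J-C
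\]
for some $c_0>0$. By \eqref{e:zeta}, we can fix $J$ such that $\|e\cdot\zeta_n\|_{(n)}\ge2$ on $A_n$ for all $e$.

On $A_n$ we also have $|\zeta_n|\le C\big(M+\sum_{j<J}\tau(\omega_{n+j})\big)$. Since $\tau\in L^2$, there is $M'$ such that $\E_n[|\zeta_n|^21_{\{|\zeta_n|>M'\}}]\le1$ on $A_n$. This proves \eqref{e:nondeg} with $c_M=e^{-M'}$.

\emph{Step 3: a convex test function.} Transport Lebesgue measure on $\cO$ to the centred ball of the same volume. The theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi03} give a convex function $u:\R^d\to\R$, with Lipschitz constant at most $C|\cO|^{1/d}$, such that the absolutely continuous part of its Hessian has determinant $1$ almost everywhere on $\cO$. By the arithmetic--geometric mean inequality, $\Delta u\ge d\,1_\cO$ as measures.

Let $k_\eps$ be the probability density proportional to $e^{-|x|/\eps}$, and put $u_\eps=u*k_\eps\in C^2$. Since $k_\eps(z+h)\ge e^{-|h|/\eps}k_\eps(z)$, we have $D^2u_\eps(z+h)\ge e^{-|h|/\eps}D^2u_\eps(z)\ge0$. Taylor's formula gives
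\begin{equation}\label{e:convex}
u_\eps(z_{n+J})-u_\eps(z_n)\ge\eps\nabla u_\eps(z_n)\cdot\zeta_n+\tfrac12\eps^2e^{-|\zeta_n|}\,\zeta_n\cdot D^2u_\eps(z_n)\zeta_n .
\end{equation}

\emph{Step 4: conclusion.} Let $A'_n$ be the event that $\Theta_n\le M$ and $\dist(\bar x_n,\R^d\setminus\cO)>\eps$. Then $A'_n\subset A_n$. On $A'_n$, the set $\cO$ contains a ball of radius $\eps$ within distance $C\eps$ of $z_n$. So $\Delta u_\eps(z_n)\ge c_1$ for some $c_1>0$ independent of $\cO$.

Take expectations in \eqref{e:convex}. The last term is always nonnegative, and $|\E_n\zeta_n|\le CJ\eps$ by \eqref{e:z}. Hence \eqref{e:nondeg} gives
\[
\tfrac12c_1c_M\,\eps^2\PP(A'_n)\le\E[u_\eps(z_{n+J})-u_\eps(z_n)]+CJ\eps^2|\cO|^{1/d}.
\]
Sum over $n\le T\eps^{-2}$. The first term on the right telescopes to $J$ differences. Each is at most $C|\cO|^{1/d}$, because $\E|z_n-\xi|$ is bounded by Lemma~\ref{l:incr} and \eqref{e:z}. Since $\PP(\Theta_n>M)\le C/M$, we conclude that
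\[
P(\cO)\le C_M|\cO|^{1/d}+C/M .
\]
Let $|\cO|\to0$ and then $M\to\infty$.
\end{proof}

\subsection{The martingale problem}

\begin{proof}[Proof of Theorem~\ref{t:abstract}(ii,iii)]
Let $X$ be a limit of $X_\eps$ under $Z\,d\PP$ along a subsequence. Fix $f\in C_c^\infty$ and $0<s<t\le T$. Let $H$ be a continuous function of finitely many values of the path on $[0,s]$, with $|H|\le1$. For bounded $\Lambda$ put
\[
\mathcal M(\Lambda)=\E\Big[H(X)\Big(f(X(t))-f(X(s))-\int_s^t\Lambda(X(t'))\,dt'\Big)\Big].
\]
We must show that $\mathcal M(\cL f)=0$.

Given $\delta>0$, choose a bounded function $Z'$, measurable with respect to some $\cF_j$, with $\E|Z-Z'|\le\delta$. Let $\cG$ be good, with complement $\cO$ and extension $\Lambda$. Define $P(\cO)$ as in Proposition~\ref{p:occ}, with $T/\bar r$ in place of $T$. If $\cO$ is empty, put $P(\cO)=0$.

Let $m=\lfloor Ns/\bar r\rfloor$. For small $\eps$, the function $Z'H(X_\eps)$ is $\cF_m$-measurable. Sum Proposition~\ref{p:gen} over $m+2K\le n<\lfloor Nt/\bar r\rfloor$. The first $2K$ steps, and the replacement of $x_n$ by $\bar x_n$, contribute $o(1)$. Letting $\eps\to0$ gives
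\[
|\mathcal M(\Lambda)|\le C\delta+C\|Z'\|_\infty\big(K\beta^K+KP(\cO)\big).
\]

Let $h$ be continuous with compact support in $\cO$ and $0\le h\le1$. For small $\eps$, $h$ vanishes within distance $\eps$ of $\cG$. Passing to the limit and letting $h\uparrow1_\cO$, we obtain
\[
\E\int_0^T1_\cO(X(t'))\,dt'\le T\delta+C\|Z'\|_\infty P(\cO).
\]
Since $\Lambda=\cL f$ off $\cO$, the bound for $\mathcal M(\Lambda)$ also holds for $\mathcal M(\cL f)$, with a larger $C$.

In (iii) we take $\cO$ empty. In (ii), Proposition~\ref{p:occ} lets us make $P(\cO)$ arbitrarily small for fixed $K$ and $Z'$. Now let $K\to\infty$ and then $\delta\to0$. Thus $\mathcal M(\cL f)=0$, and the case $s=0$ follows by continuity.

So $X$ solves the martingale problem for $\cL$ and is a weak solution of \eqref{e:sde}. Corollary~\ref{c:tight} and Proposition~\ref{p:coeff}(c) complete the proof.
\end{proof}

\section{Drifts that are only continuous in the fast variable}\label{s:drift}

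Lemma~\ref{l:future} uses the H\"older continuity of $a$ in $y$. To remove it, we bound the derivative of the solution map by a Kolmogorov argument, as is usual for stochastic flows \cite{Kun90}.

Fix $\alpha\in(0,1)$ with $a\in C^{1+\alpha,0}$ and $b\in C_0^{2+\alpha,\kappa}$. Mollifying in $x$ and using a Lipschitz partition of unity in $y$, we find $a_k\in C^{3,\kappa}$ that are bounded in $C^{1+\alpha,0}$ and converge to $a$ locally uniformly. Let $\psi_s$ be the solution map of \eqref{e:ind} from time $0$ to time $s$, with $c=\eps b+N^{-1}a_k$. Put
\[
\mathcal J_s(x)=\diag\big(D\psi_s(x),\,(D\psi_s(x)^{-1})^{\mathsf T}\big).
\]

\begin{lemma}\label{l:flow}
For each $T>0$, the quantity
$\limsup_{\eps\to0}\E\sup_{s\le TN}\sup_{|x-\xi|\le1}|\mathcal J_s(x)|$
is bounded uniformly in $k$.
\end{lemma}

\begin{proof}
For $0<|x'-x|<1$, put $z=\psi_s(x)$, $h=\psi_s(x')-\psi_s(x)$ and
\[
\Xi=(\Xi_1,\Xi_2)=\big(\mathcal J_s(x),\ |h|^{-\alpha}(\mathcal J_s(x')-\mathcal J_s(x))\big).
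\]
Let $A=\diag(D_xc,-D_xc^{\mathsf T})$ and $\bar A=\int_0^1D_xc(z+th)\,dt$. Suppressing the argument $\gamma(s)$ and the common factor $\rho_\eps(s)$, we have
\begin{gather*}
\dot z=c(z),\qquad\dot h=\bar Ah,\qquad\dot\Xi_1=A(z)\Xi_1,\\
\dot\Xi_2=A(z+h)\Xi_2+\frac{A(z+h)-A(z)}{|h|^\alpha}\,\Xi_1-\alpha\frac{h\cdot\bar Ah}{|h|^2}\,\Xi_2 .
\end{gather*}
In $\bar A$, in $A(z+h)$ and in the difference quotient, replace $h$ by $h/\max(1,|h|)$. Pass to the variables
\[
\big(z,\ \log|h|,\ h/|h|,\ \log|\Xi|,\ \Xi/|\Xi|\big),
\]
and extend the vector field off the two unit spheres using a cutoff.

The result is a system of the form \eqref{e:ind}, whose vector field depends linearly on $c$. The part coming from $b$ lies in $\Lip_0^\kappa$. Indeed, for $|h|\le1$, the $z$-derivative of $|h|^{-\alpha}(D_xb(z+h)-D_xb(z))$ is bounded because $D_x^2b$ is $\alpha$-H\"older. Its derivatives in $\log|h|$ and $h/|h|$ are $O(|h|^{1-\alpha})$. The other terms need only a bound on $D_x^2b$. The part coming from $a_k$ satisfies (A), and its supremum is bounded uniformly in $k$.

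By Lemma~\ref{l:exp}, all moments of $\sup_s|h|/|x'-x|$ and of $\sup_s|\Xi|$ are bounded for this modified system. The bounds are uniform in $x$, $x'$ and $k$, for $\eps$ below a threshold independent of $x$ and $x'$.

The modification never affects $\Xi_1$, so $\sup_s|\mathcal J_s(x)|$ has bounded moments. It affects the other variables only if $|h|$ reaches $1$, which has probability $O(|x'-x|^p)$ for every $p$. Applying the Cauchy--Schwarz inequality on and off this event,
\[
\E\sup_{s\le TN}|\mathcal J_s(x')-\mathcal J_s(x)|^p\le C_p|x'-x|^{\alpha p}.
\]
Kolmogorov's continuity criterion, with $\alpha p>d$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:abstract}(iv)]
Let $x(s)$ solve \eqref{e:ind} with the drift $a$, and put $w(s)=\psi_s^{-1}(x(s))$. Then $w(0)=\xi$ and
\[
\dot w=N^{-1}\rho_\eps(s)\,D\psi_s(w)^{-1}(a-a_k)\big(x(s),\gamma(s)\big).
\]
Fix $T'>0$. Let $M$ be the largest of $\sup_{s\le T'N}\sup_{|x-\xi|\le1}|\mathcal J_s(x)|$, $\sup_{s\le T'N}|\psi_s(\xi)|$ and $N^{-1}\int_0^{T'N}\rho_\eps\,ds$. By Lemmas \ref{l:exp} and \ref{l:flow}, $\limsup_{\eps\to0}\E M$ is bounded uniformly in $k$.

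Put $\delta_k=\sup\{|a-a_k|(x,y):|x|\le2M,\ y\in\Omega\}$. While $|w-\xi|\le1$, we have $|x(s)|\le2M$, and so $|w-\xi|\le M^2\delta_k$. If $M^2\delta_k<1$, it follows that
\[
\sup_{s\le T'N}|x(s)-\psi_s(\xi)|\le M^3\delta_k .
\]

Let $x_\eps^{(k)}$ solve \eqref{e:odeN} with drift $a_k$. When no excursion is deleted, $x_\eps$ and $x^{(k)}_\eps$ are obtained from $x(s)$ and $\psi_s(\xi)$ by the same time change. Taking $T'=2T/\bar r$, we obtain for every $\delta>0$
\[
\lim_{k\to\infty}\limsup_{\eps\to0}\PP\Big(\sup_{t\le T}|x_\eps-x_\eps^{(k)}|>\delta\Big)=0,
\]
and the same holds under $Z\,d\PP$.

By part (iii), $x_\eps^{(k)}\to_wX^{(k)}$, the solution of \eqref{e:sde} with $a_k$ in place of $a$. The drifts of these equations are uniformly bounded, uniformly Lipschitz, and converge locally uniformly to $\tilde a$. Hence $X^{(k)}\to_wX$, and the result follows.
\end{proof}

\section{Borderline flows}\label{s:border}

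\subsection{Intermittent semiflows}

Let $\Pi$ be the map of \cite{LSV99} with exponent $\frac12$. Thus $\Pi z=z(1+\sqrt{2z})$ on $[0,\frac12)$ and $\Pi z=2z-1$ on $[\frac12,1]$. Consider the suspension with a H\"older roof function $h>0$. Remark~\ref{r:young} applies with $R$ the first return time to $[\frac12,1]$, and $\nu(R>t)\sim c_*t^{-2}$ for some $c_*>0$ \cite{G04}.

An excursion has boundedly many iterates outside any given neighbourhood of $0$. So, with $I(v)=\int_0^{h(0)}v(0,s)\,ds$,
\[
S(v,w)=\tfrac12R^2\big(I(v)I(w)+o(1)\big)\quad\text{uniformly as }R\to\infty .
\]
Since $\int_{\tau\le t}R^2d\nu\sim2c_*\log t$, case (II) holds with $\ell=\log$ and $\B(v,w)=c_*I(v)I(w)/\bar r$. The limit equation is
\[
dX=\bar a(X)\,dt+(2c_*/\bar r)^{1/2}\,I(b(X,\cdot))\circ dB,
\]
with a scalar Brownian motion $B$.

\subsection{The infinite horizon Lorentz gas}

Let $\Pi$ be the collision map, $\mu_\Pi$ its invariant Liouville measure, and $h$ the free flight time. Note that $\inf h>0$. We use three known facts.
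\begin{itemize}
\item[(L1)] The map $\Pi$ is modelled by a Young tower whose return time $R$ has exponential tails \cite{Y98,Ch99}. Points of one partition element follow the same sequence of lifted scatterers up to time $R$.
\item[(L2)] We have $\mu_\Pi(h>t)=O(t^{-2})$. Every sufficiently long flight crosses a corridor from one side to the other at a small angle, and lies in it except for end pieces of bounded length \cite{Bl92,SzV07}.
\item[(L3)] There is $\delta>0$ such that, for each $V>0$,
\[
\mu_\Pi\big(m\le h<m+1,\ h\circ\Pi^j>m^{5/6}\text{ for some }0<|j|\le V\log m\big)=O(m^{-3-\delta}).
\]
This is a weak form of \cite[Lemma 16]{SzV07}, combined with time reversal.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:lorentz}]
Define $Y,\nu,\rho$ as in Remark~\ref{r:young}. By \eqref{e:young} and (L1), corresponding flights of $\omega$ and $\omega'$ have endpoints and directions within $C\theta^n$ of each other. The same is then true of their lengths, and of points that divide them in the same ratio. Since $R\le Cr$, Assumption~\ref{a:reg} holds with $r\le\tau\le Cr$.

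\emph{Step 1: one flight dominates.} The argument follows \cite{SzV07}. Let $h_j=h(\Pi^j\gamma_0)$ for $0\le j<R$. Put $H=\max_jh_j$ and $\mathcal E=\{r>H+H^{9/10}\}$. For every set $A$ of collisions,
\[
\int\sum_{j<R}1_A(\Pi^j\gamma_0)\,d\nu=\mu_\Pi(A)\int R\,d\nu .
\]
In particular $\nu(H>t)=O(t^{-2})$.

We claim that $\int_{\mathcal E}r^2d\nu<\infty$. Always $r\le RH$. On $\{R>V\log H\}$ this gives $r\le Re^{R/V}$, which is square integrable for large $V$. On the rest of $\mathcal E$, suppose that $m\le H<m+1$ with $m$ large. Then a second flight of the excursion has length at least $H^{9/10}/(V\log H)>m^{5/6}$. By (L3), these excursions contribute at most
\[
C\sum_mm^2(\log m)^2m^{-3-\delta}<\infty .
\]
For bounded $H$ and $R\le V\log H$, the roof $r$ is bounded. This proves the claim.

Off $\mathcal E$ we have $\tau\le CH$. Therefore $\nu(\tau>t)=O(t^{-2})$, and the moment conditions in (II) hold with $\ell=\log$.

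\emph{Step 2: reduction to single flights.} Let $S_j$ be the iterated integral of $v,w$ over the $j$th flight. Off $\mathcal E$, all flights other than the longest have total length at most $H^{9/10}$. Hence
\[
\Big|S(v,w)1_{\{\tau\le t\}}-\sum_{j<R}S_j1_{\{h_j\le t\}}\Big|\le C\big(r^21_{\mathcal E}+H^{19/10}+H^21_{\{t/C<H\le t\}}\big).
\]
The integral of the right side is bounded uniformly in $t$. For $y\in\Omega$, let $h(y)$ be the length of the flight through $y$, and let $h^+(y)$ be the time to the next collision. We obtain
\begin{equation}\label{e:single}
\frac1{\bar r}\int_{\tau\le t}S(v,w)\,d\nu=\int_{h\le t}v(y)\int_0^{h^+(y)}w(\phi_sy)\,ds\,d\mu(y)+O(1).
\end{equation}

\emph{Step 3: corridors.} Discard the flights of bounded length, and the end pieces described in (L2). This changes the iterated integral over a flight by $O(h)$, and hence changes \eqref{e:single} by $O(1)$.

In a corridor $\cC$ of width $D$, write $y=(q,\vartheta)$, where $\vartheta$ is the angle with $e_\cC$ and $|\vartheta|\le\vartheta_0$. Then $d\mu=dq\,d\vartheta/(2\pi|Q|)$ and $h=D/|\sin\vartheta|+O(1)$. The inner integral in \eqref{e:single} is $O(1/|\vartheta|)$. So the condition $h\le t$ may be replaced by $|\vartheta|\ge1/t$, at a cost $O(1)$.

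Let $z\in(0,D)$ be the height of $q$ in the corridor. Let $\bar w(z)$ be the average of $w(\cdot,e_\cC)$ over the circle at height $z$. The height changes by $O(|\vartheta|)$ during each turn around the cylinder, so the inner integral equals
\[
\frac1{|\vartheta|}\Big(\int_z^D\bar w+O(|\vartheta|^\kappa)\Big)\quad\text{for }\vartheta>0,\qquad\frac1{|\vartheta|}\Big(\int_0^z\bar w+O(|\vartheta|^\kappa)\Big)\quad\text{for }\vartheta<0 .
\]
Also $v(q,\vartheta)=v(q,e_\cC)+O(|\vartheta|^\kappa)$. Adding the two signs removes the dependence on $z$, and $\int_0^D\bar w=L_\cC^{-1}\int_\cC w(q,e_\cC)\,dq$. Integrating over $1/t\le|\vartheta|\le\vartheta_0$ shows that the limit in (II) exists, with
\[
\B(v,w)=\frac1{2\pi|Q|}\sum_\cC\frac1{L_\cC}\int_\cC v(q,e_\cC)\,dq\int_\cC w(q,e_\cC)\,dq .
\]
Thus $\Sigma=\sum_\cC b_\cC\otimes b_\cC$ and $\tilde a=\bar a+\frac12\sum_\cC(Db_\cC)b_\cC$. These are the coefficients of the It\^o form of the stated equation. Theorem~\ref{t:abstract} and Proposition~\ref{p:coeff}(c) finish the proof.
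\end{proof}

\section{Sharpness}\label{s:sharp}

Let $\Omega$ be the suspension, with roof function $1$, of a horseshoe conjugate to the full shift on $\{\pm1\}^2$. Let $\mu$ be the measure of maximal entropy. Points are written $(\omega,s)$ with $s\in[0,1)$ and $\omega_n=(\omega_n^1,\omega_n^2)$. The signs $\omega_n^i$ are independent and symmetric, and the initial phase $s_0$ is uniform and independent of them.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
(a) Let $\varphi\ge0$ be smooth and supported in $(\frac12,1)$, with $\int\varphi=1$. Put $u(s)=\int_0^s\varphi$. Choose a strictly decreasing sequence $\eps_k\le\frac12$ of powers of $2$ such that
\[
\varpi(t)\ge k^2t\ \text{ for }t\le\eps_k,\qquad4\pi^2\eps_k\sum_{j<k}j/\eps_j\le1 .
\]
Define
\[
h(x)=\sum_{k\ge1}k\eps_k\cos(2\pi x/\eps_k),\qquad b(x,\omega,s)=\varphi(s)\big(\omega_0^1,\ \omega_0^2+h(x^1)\cos2\pi u(s)\big).
\]
For $\eps_{k+1}<t\le\eps_k$,
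\[
|h(x+t)-h(x)|\le2\pi t\sum_{j\le k}j+2\sum_{j>k}j\eps_j\le Ck^2t\le C\varpi(t).
\]
The system is triangular, so it is uniquely solvable. The integral of $b(x,\cdot)$ over an excursion is $(\omega_0^1,\omega_0^2)$. Hence $b$ has mean zero and $\Sigma\equiv I$.

Take $\eps=\eps_k$ and suppose that $s_0<\frac12$. At the start of each excursion $x^1\in\eps\Z$. During excursion $n$, the coordinate $x^2$ increases by
\[
\eps\omega_n^2+\eps\int_0^1h(x^1+\eps\omega_n^1u)\cos(2\pi u)\,du,
\]
where $x^1$ is the value at the start. The $k$th term of $h$ contributes $k\eps/2$ to the integral. The later terms contribute $0$, by orthogonality. The earlier terms contribute at most $\eps$ in absolute value, by Taylor's formula, since $\cos2\pi u$ is orthogonal to $1$ and $u$. Summing over $\eps^{-2}$ excursions,
\[
x_\eps^2(1)\ge\eps\sum_{0\le n<\eps^{-2}}\omega_n^2+\frac k2-1\quad\text{on }\{s_0<\tfrac12\}.
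\]
The first term on the right has variance $1$, and the event has probability $\frac12$. So $x_\eps$ is not tight.

(b) Let $V(s)=\cos2\pi s$ and $b(x,\omega,s)=\big(V'(s),\ \min(|x^1|,1)V(s)\big)$. The integral of $b(x,\cdot)$ over each excursion vanishes, so $\Sigma\equiv0$. We have $x_\eps^1(t)=\eps\big(V(s_0+\eps^{-2}t)-V(s_0)\big)$. Therefore $x_\eps$ converges uniformly to
\[
X(t)=(0,\,m(s_0)t),\qquad m(s_0)=\int_0^1|V(s)-V(s_0)|\,V(s)\,ds .
\]
The function $m$ is continuous, with $m(0)=-\frac12$ and $m(\frac12)=\frac12$. So any set of initial phases of full measure contains two phases with distinct positive values of $m$. If $X$ solved $\dot X=\tilde a(X)$, then $\tilde a^2(0,x^2)$ would equal both values for almost every small $x^2>0$. This is impossible.
\end{proof}

\end{document}
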